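\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Hom}{\operatorname{Hom}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Free fields of bounded operators and infinite $*$-regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Regular rings with involution serve as algebraic models for lattices of subspaces of a Hilbert space, and Handelman asked whether they are always directly finite.
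For rings of bounded operators, spectral theory points to a positive answer: such a ring contains no proper isometry, and it is directly finite once it contains the real scalars.
We show that the answer for bounded operators is nevertheless negative.
There is a $*$-regular ring of bounded operators on $\ell^2(\N)$, containing all algebraic scalars, in which some element is left invertible but not right invertible.
It comes from a realisation of Cohn's free skew field inside a $C^*$-algebra.
The main theorem says that an AH algebra with slow dimension growth contains a dense $*$-closed skew field if and only if it has stable rank one and real rank zero.
In that case a generic sequence of self-adjoint elements generates the free field over the algebraic numbers.
\end{abstract}

\tableofcontents

\section{Regular rings of operators}

Regular rings go back to von Neumann's search for lattices of subspaces that remain modular in infinite dimensions.
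A unital ring $R$ is \emph{regular} if for each $a \in R$ there is a $b \in R$ with $aba = a$.
It is \emph{$*$-regular} if it also carries an involution for which $a^*a = 0$ implies $a = 0$.
The most concrete examples are the regular unital subrings $R \subset B(H)$ that are closed under adjoints.
We call these \emph{$*$-regular rings of operators}.
Every element of such a ring has closed range, because $a$ has the same range as the idempotent $ab$.

A ring is \emph{directly finite} if $ba = 1$ implies $ab = 1$.
Kaplansky proved that a $*$-regular ring is directly finite when its lattice of projections is complete \cite{kaplansky}.
Handelman asked whether every $*$-regular ring is directly finite, or even unit-regular \cite[Problem 48]{goodearl}.
Here we study this question for rings of operators, where the obvious attempt at a counterexample fails at once.
The unilateral shift $W$ is only left invertible, but the range of $1 - W$ is not closed, and so $W$ lies in no regular ring of operators.
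This is an instance of a general obstruction:

\begin{thm}[\cite{aramenal}]\label{thm:aramenal}
In a $*$-regular ring, $u^*u = 1$ implies $uu^* = 1$.
\end{thm}

If $R \subset B(H)$ contains the real scalars, then any left invertible element of $R$ can be normalised to an isometry in $R$, and $R$ is directly finite (Lemma \ref{lem:real}).
A counterexample therefore needs a smaller field of scalars.
It also needs a left invertible operator $S$ such that every rational expression in $S$ and $S^*$ has closed range.
We will meet all of these conditions simultaneously by making $S$ generic.

Throughout, $k \subset \C$ is a countable algebraically closed subfield that is stable under complex conjugation, for example the field of algebraic numbers.
Let $k\langle x \rangle = k\langle x_1, x_2, \dots \rangle$ be the free algebra, with the conjugate-linear involution that fixes each $x_l$.
An $n \times n$ matrix over $k\langle x\rangle$ is \emph{full} if it is not the product of an $n \times r$ and an $r \times n$ matrix with $r < n$.
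Rational expressions are governed by the following theorem of Cohn.

\begin{thm}[{\cite[Section 7.5]{cohn}}]\label{thm:cohn}
There is a skew field $\calF \supset k\langle x \rangle$, the \emph{free field}, over which all full matrices are invertible.
Every unital ring homomorphism $k\langle x \rangle \to B$ that sends all full matrices to invertible matrices extends uniquely to $\calF$.
\end{thm}

Adjoints of full matrices are full, so the involution extends to $\calF$.
By uniqueness, the extension of a $*$-homomorphism is again a $*$-homomorphism.

Our aim is to place $\calF$ inside a $C^*$-algebra.
Recall that a unital $C^*$-algebra $\calA$ has \emph{stable rank one} if its invertible elements are dense.
It has \emph{real rank zero} if its invertible self-adjoint elements are dense in the self-adjoint part $\calA_\sa$.
These conditions say that the two polynomials $x_1 + ix_2$ and $x_1$ are generically invertible.
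For a large class of algebras (Definition \ref{defn:slow}) we show that this already forces every full matrix to be generically invertible.

\begin{thm}\label{thm:main}
For a unital AH algebra $\calA$ with slow dimension growth the following are equivalent:
\begin{enumerate}
    \item $\calA$ has stable rank one and real rank zero.
    \item $\calA$ has a dense subring that is a skew field and is closed under adjoints.
    \item For a comeagre set of sequences $X \in \calA_\sa^\N$, the assignment $x_l \mapsto X_l$ extends to a $k$-linear $*$-embedding $\calF \to \calA$ with dense image.
\end{enumerate}
\end{thm}

The theorem applies to algebras with non-zero $K_1$, such as the Bunce--Deddens algebras.
There the elements of the free field acquire a Fredholm index, and this answers the question above.

\begin{thm}\label{thm:ring}
For each $0 < \varepsilon < 1$ there is a $*$-regular ring of operators $R \subset B(\ell^2(\N))$ that contains $k$ and an operator $S$ with $\|S - W\| < \varepsilon$.
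The ring $R$ is not directly finite.
\end{thm}

Direct finiteness of rings represented on inner product spaces has been studied by Herrmann.
A positive answer is claimed in \cite{herrmann19}, and Theorem \ref{thm:ring} is incompatible with that claim.
The same author later proposed a counterexample built from shift operators \cite{herrmann24}, which to our knowledge has been withdrawn.
Realisations of the free field by \emph{unbounded} operators are known from the work of Linnell \cite{linnell} and of Mai, Speicher and Yin \cite{msy}.
They live in the affiliated operators of a finite von Neumann algebra, where there is no index.
For bounded operators, the Gelfand--Mazur theorem rules out complex scalars, and a theorem of Holland places every archimedean ordered $*$-field inside the quaternions \cite{holland}.
Our skew fields escape the latter result because the operator order on them is only partial.

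Several of our tools are borrowed.
Pulling back a field from the operators modulo finite rank is the device behind Bergman's examples of regular rings \cite[Examples 4.26 and 5.10]{goodearl}.
The treatment of irreducible pencils in Section \ref{sec:pencils} follows King \cite{king} and Helton, Klep and Vol\v{c}i\v{c} \cite{hkv}.
General position under slow dimension growth is used as in \cite{bdr}, and opening countably many spectral gaps by a Baire argument is modelled on \cite{avronsimon}.
What we add is a way of turning an arbitrary perturbation of a matrix into a perturbation of its variables (Lemmas \ref{lem:test} and \ref{lem:simulate}).

In Section \ref{sec:applications} we also construct a stably finite $*$-regular ring of operators that is not unit-regular, and a modular ortholattice of closed subspaces in which perspectivity is not transitive.

\section{Pencils and their adjoints}\label{sec:pencils}

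As a first step we replace full matrices by matrices of degree one that cannot be decomposed any further.
The involution then divides these into two classes, matching the two hypotheses in Theorem \ref{thm:main}(1).

\begin{defn}
A \emph{pencil} is an expression $L = A_0 + A_1x_1 + \dots + A_gx_g$ with linear maps $A_l \colon \C^n \to \C^m$.
Its value at a tuple $X$ in a unital complex algebra is
\[
    L(X) = A_0 \otimes 1 + \sum_{l=1}^g A_l \otimes X_l .
\]
For a subspace $E \subset \C^n$ we put $LE = \sum_{l=0}^g A_lE$, and we call $E$ \emph{tight} if $\dim LE = \dim E$.
We say that $L$ is
\begin{itemize}
    \item \emph{non-shrinking} if $\dim LE \geq \dim E$ for all $E$,
    \item \emph{expanding} if $\dim LE > \dim E$ for all $E \neq 0$,
    \item \emph{irreducible} if $m = n \geq 1$, $L$ is non-shrinking, and $0$ and $\C^n$ are the only tight subspaces.
\end{itemize}
The \emph{adjoint} of $L$ is $L^* = A_0^* + \sum_l A_l^*x_l$.
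A \emph{morphism} $L \to L'$ is a pair of linear maps $(\alpha, \beta)$ with $\beta A_l = A_l' \alpha$ for $0 \leq l \leq g$.
\end{defn}

Direct sums of non-shrinking pencils are non-shrinking.
Indeed, for a subspace $E$ of the source of $L \oplus L'$, let $E_1$ be its intersection with the first summand and $E_2$ its projection to the second.
Then $\dim (L \oplus L')E \geq \dim LE_1 + \dim L'E_2 \geq \dim E$.

\begin{ex}
The $1 \times 1$ pencils $x_1$ and $x_1 + ix_2$ are irreducible.
The first equals its adjoint, while the second is not even isomorphic to its adjoint.
The column $(x_1, x_2)^T$ is expanding.
\end{ex}

\begin{lem}\label{lem:linearise}
For each full matrix $M$ over $k\langle x\rangle$ there are finitely many irreducible pencils $L_j$ with the following property.
If $X$ is a tuple in a unital complex algebra and all $L_j(X)$ are invertible, then $M(X)$ is invertible.
\end{lem}
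\begin{proof}
Repeated use of Higman's identity
\[
    \begin{pmatrix} 1 & -b \\ 0 & 1 \end{pmatrix}
    \begin{pmatrix} a + bc & 0 \\ 0 & 1 \end{pmatrix}
    \begin{pmatrix} 1 & 0 \\ c & 1 \end{pmatrix}
    = \begin{pmatrix} a & -b \\ c & 1 \end{pmatrix}
\]
gives $M \oplus 1 = PLQ$, where $P$ and $Q$ are invertible over $k\langle x \rangle$ and $L$ is a square pencil with coefficients in $k$.
By Theorem \ref{thm:cohn}, $L$ is invertible over $\calF$.
Since $L$ maps $E \otimes_k \calF$ into $LE \otimes_k \calF$, it shrinks no subspace $E$ defined over $k$.
The subspaces of a given dimension that $L$ shrinks form a subvariety of a Grassmannian, defined over the algebraically closed field $k$.
Hence $L$ shrinks no complex subspace either.

If $L$ has a proper non-zero tight subspace $E$, choose bases adapted to $E$ in the source and to $LE$ in the target.
Then $L$ is block triangular, and its two diagonal blocks are square and non-shrinking.
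A block triangular matrix with invertible diagonal blocks is invertible, so we conclude by induction on the size.
\end{proof}

\begin{lem}\label{lem:schur}
Every non-zero morphism between irreducible pencils is an isomorphism, and every endomorphism of an irreducible pencil is a scalar.
\end{lem}
\begin{proof}
Let $(\alpha, \beta) \colon L \to L'$ be a morphism.
We have $L(\ker \alpha) \subset \ker \beta$ and $L'(\ran \alpha) \subset \ran \beta$, and therefore $\dim \ker \alpha \leq \dim \ker \beta$ and $\rk \alpha \leq \rk \beta$.
As $L$ is square, both inequalities are equalities, and so $\ker \alpha$ and $\ran \alpha$ are tight.
Thus $\alpha$ and $\beta$ are both zero or both invertible.
For the second claim, subtract an eigenvalue of $\alpha$.
\end{proof}

\begin{lem}\label{lem:adjoint}
Let $L$ be an irreducible pencil of size $d$.
\begin{enumerate}
    \item $L^*$ is irreducible.
    \item If $L \cong L^*$, then there is an invertible scalar matrix $P$ with $(PL)^* = PL$.
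    \item If $L$ is not constant, then $\sum_{l \geq 1} A_l\C^d = \C^d$.
\end{enumerate}
\end{lem}
\begin{proof}
For a subspace $F$ put $E = (L^*F)^\perp$.
Then $LE \subset F^\perp$, so
\[
    d - \dim L^*F = \dim E \leq \dim LE \leq d - \dim F.
\]
Hence $L^*$ is non-shrinking.
If $F$ is tight for $L^*$, then $E$ is tight for $L$ and has dimension $d - \dim F$.
This proves (1).

For (2), the space $\Hom(L, L^*)$ is one-dimensional by Lemma \ref{lem:schur}.
It carries the conjugate-linear involution $(\alpha, \beta) \mapsto (\beta^*, \alpha^*)$, which has a non-zero fixed point $(\alpha, \alpha^*)$.
Then $\alpha$ is invertible and $\alpha^*A_l = A_l^*\alpha$ for all $l$, so we may take $P = \alpha^*$.

For (3), suppose that a non-zero functional $\lambda$ satisfies $\lambda A_l = 0$ for all $l \geq 1$.
The subspace $E = \ker(\lambda A_0)$ has dimension at least $d-1$, and $LE \subset \ker \lambda$.
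So $E$ is tight of dimension $d-1$.
This forces $d = 1$, and then $L$ is constant.
\end{proof}

\section{Expanding pencils and general position}

One cannot make an irreducible pencil invertible by general position alone.
If $L = L^*$, then $\det L$ is real on tuples of Hermitian matrices, and already a path of such tuples may be forced to cross its zero set.
Expanding pencils behave much better, because their singular locus has a codimension that grows with the size of the matrices.

\begin{lem}\label{lem:codim}
Let $L$ be an expanding pencil with $n$ columns.
The $g$-tuples $X$ of Hermitian $N \times N$ matrices for which $L(X)$ is not injective form a real algebraic set of codimension at least $N - n^2$.
\end{lem}
\begin{proof}
The Hermitian tuples are the real points of $M_N(\C)^g$, and the real points of a complex algebraic set have real dimension at most its complex dimension.
It therefore suffices to prove the same bound for complex tuples and complex codimension.

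The vectors $v \in \C^n \otimes \C^N$ of tensor rank $e \geq 1$ form a variety of dimension $e(n + N - e)$.
Write such a vector as $v = \sum_{i=1}^e a_i \otimes v_i$, where the $v_i$ are linearly independent and the $a_i$ are a basis of a subspace $E \subset \C^n$.
The vectors $X_lv_i$ can be prescribed arbitrarily.
So the linear map $X \mapsto \sum_{l \geq 1} (A_l \otimes X_l)v$ has image $F \otimes \C^N$, where $F = \sum_{l \geq 1} A_lE$.
If the equation $L(X)v = 0$ has a solution, then $A_0E \subset F$, that is, $F = LE$.
In that case the solutions form an affine space of codimension $N \dim LE \geq (e+1)N$.

Thus the pairs $(X, v)$ with $L(X)v = 0$ and $v$ of rank $e$ form a set of dimension at most
\[
    e(n + N - e) + gN^2 - (e+1)N = gN^2 - N + e(n-e).
\]
Projecting to $X$ and taking the union over $e$ gives the claim.
\end{proof}

\begin{defn}\label{defn:slow}
A \emph{unital AH algebra with slow dimension growth} is the limit of a sequence of unital $*$-homomorphisms $\calB_1 \to \calB_2 \to \cdots$ of the following kind.
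Each $\calB_j$ is a finite direct sum of algebras $pM_r(C(\Omega))p$, with $\Omega$ a connected finite polyhedron and $p$ a non-zero projection.
Moreover, the maximum of $(1 + \dim \Omega)/\rk p$ over the summands of $\calB_j$ tends to zero.
\end{defn}

Note that our convention makes the ranks tend to infinity even when all $\Omega$ are points.
We say that a rectangular matrix $a$ over a $C^*$-algebra is \emph{bounded below} if $a^*a$ is invertible.
This is an open condition, and it is preserved by unital $*$-homomorphisms.

\begin{lem}\label{lem:generalposition}
Let $\calA$ be a unital AH algebra with slow dimension growth and let $L$ be an expanding pencil.
Then $L(X)$ is bounded below for a dense set of $X \in \calA_\sa^g$.
\end{lem}
\begin{proof}
Let $L$ have $n$ columns.
It suffices to prove the statement for $\calB_j$ with $j$ large.
So we may replace $\calA$ by $\calB = pM_r(C(\Omega))p$, where $N = \rk p$ satisfies $N - n^2 > \dim \Omega$.
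Here $L(X)$ is bounded below as soon as it is injective at every point of $\Omega$.

Let $\sigma$ be a closed simplex of $\Omega$.
Since $\sigma$ is contractible, restriction gives a surjection $\calB \to C(\sigma, M_N(\C))$, which is an open map on self-adjoint parts.
Any self-adjoint tuple over $\sigma$ can be approximated by a polynomial one, say $X$.
Let $Z$ be the algebraic set from Lemma \ref{lem:codim}.
The set $\{z - X(\omega) : z \in Z,\ \omega \in \sigma\}$ is semialgebraic of dimension less than $gN^2$.
So there are arbitrarily small constant Hermitian tuples $C$ for which $X + C$ avoids $Z$ on all of $\sigma$.

It follows that the tuples in $\calB_\sa^g$ for which $L(X)$ is injective over $\sigma$ form a dense open set.
Now intersect these sets over the finitely many simplices.
\end{proof}

To bring this to bear on an irreducible pencil, we attach an expanding pencil to it.
By Lemma \ref{lem:adjoint}(2) we lose nothing by assuming that either $L = L^*$ or $L \not\cong L^*$.

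\begin{defn}\label{defn:test}
Let $L$ be a non-constant irreducible pencil of size $d$.
If $L = L^*$, we put
\[
    K = L^{\oplus d}, \qquad \rho(v^1, \dots, v^d) = \sum_{i=1}^d v^i_i ,
\]
where $v^i_i$ is the $i$-th coordinate of $v^i \in \C^d$.
If $L \not\cong L^*$, we put
\[
    K = L^{\oplus d} \oplus (L^*)^{\oplus d}, \qquad \rho(v^1, \dots, v^d, w^1, \dots, w^d) = \sum_{i=1}^d (v^i_i + w^i_i).
\]
In both cases, the \emph{test pencil} $\widetilde L$ is obtained by appending the constant row $\rho$ to $K$.
\end{defn}

\begin{lem}\label{lem:test}
The test pencil is expanding.
\end{lem}
\begin{proof}
Let $E$ be a non-zero subspace of the source.
Forgetting the last coordinate maps $\widetilde LE$ onto $KE$, and $K$ is non-shrinking.
So we may assume that $E$ is tight for $K$, and we have to show that $\widetilde LE$ contains the vector $(0, \dots, 0, 1)$.

Let $E_0 \subset E$ be a minimal non-zero tight subspace.
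The restriction of $K$ to $E_0 \to KE_0$ is an irreducible pencil, and it has a non-zero morphism to one of the summands of $K$.
By Lemma \ref{lem:schur} it is isomorphic to $L$ or to $L^*$, and by symmetry we may assume the former.
By the same lemma, its morphisms to the copies of $L$ are scalars, and its morphisms to the copies of $L^*$ in the second case of Definition \ref{defn:test} are zero.
Hence there is a non-zero $y \in \C^d$ such that $E_0$ consists of the vectors
\[
    \iota(v) = (y_1v, \dots, y_dv), \qquad v \in \C^d,
\]
in the source of $L^{\oplus d}$.

Choose $v$ with $\rho(\iota(v)) = \sum_i y_iv_i = 1$.
By Lemma \ref{lem:adjoint}(3) we can write $A_0v = \sum_{l \geq 1} A_lu_l$.
If $\widetilde A_l$ denote the coefficients of $\widetilde L$, then
\[
    \widetilde A_0 \iota(v) - \sum_{l \geq 1} \widetilde A_l \iota(u_l) = (0, \dots, 0, 1),
\]
because the row $\rho$ only contributes to $\widetilde A_0$.
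\end{proof}

\section{Perturbing the variables}

Stable rank one and real rank zero allow us to make the matrix $L(X)$ invertible by a small perturbation, but the perturbed matrix will not be of the form $L(X')$.
In this section we use the test pencil to correct this.
The point is that a perturbation only matters on the part of the space where $L(X)$ is almost zero, and on that part every perturbation can be imitated by moving one variable.

Fix a unital $C^*$-algebra $\calA \subset B(H)$.
For $a \in M_d(\calA)$ and $r > 0$ we write
\[
    \Pi_r = 1_{[0,r^2]}(a^*a), \qquad \Pi_r' = 1_{[0,r^2]}(aa^*)
\]
for the spectral projections in $B(H^d)$.
By polar decomposition $a\Pi_r = \Pi_r'a$, and $a$ maps the range of $1 - \Pi_r$ bijectively onto the range of $1 - \Pi_r'$, with an inverse of norm at most $1/r$.

\begin{lem}\label{lem:simulate}
Let $L$ be as in Definition \ref{defn:test} and fix $l \geq 1$ with $A_l \neq 0$.
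Let $X \in \calA_\sa^g$ be such that $\widetilde L(X)$ is bounded below, and put $a = L(X)$.
Then there is a constant $c \geq 1$ with the following property.
For each $z \in M_d(\calA)$, assumed self-adjoint if $L = L^*$, there is a $Y \in \calA_\sa$ with
\[
    \|A_l \otimes Y\| \leq c\|z\|
    \qquad \text{and} \qquad
    \|\Pi_r'(A_l \otimes Y - z)\Pi_r\| \leq cr^2\|z\| \quad \text{for all } 0 < r \leq 1.
\]
\end{lem}
\begin{proof}
Write $\kappa = K(X)$, and regard $\rho$ as a row over $\calA$.
By assumption,
\[
    G = \widetilde L(X)^*\widetilde L(X) = \kappa^*\kappa + \rho^*\rho
\]
is invertible.
Given a self-adjoint matrix $Z$ over $\calA$ of the same size as $G$, put
\[
    Y = \rho\, G^{-1} Z G^{-1} \rho^* \in \calA_\sa .
\]
Since $\rho^*\rho\, G^{-1} = 1 - \kappa^*\kappa\, G^{-1}$, we have
\[
    \rho^*Y\rho = (1 - \kappa^*\kappa\, G^{-1})\, Z\, (1 - G^{-1}\kappa^*\kappa).
\]
The projection $\Theta = 1_{[0,r^2]}(\kappa^*\kappa)$ satisfies $\|\Theta\kappa^*\kappa\| \leq r^2$.
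For $r \leq 1$ we therefore get
\begin{equation}\label{eq:approx}
    \|\Theta(\rho^*Y\rho - Z)\Theta\| \leq \left(2\|G^{-1}\| + \|G^{-1}\|^2\right) r^2 \|Z\|.
\end{equation}

It remains to choose $Z$.
We view $Z$ and $\rho^*Y\rho$ as block matrices with blocks in $M_d(\calA)$, one block row for each summand of $K$.
Let $e_{ij} \in M_d(\C)$ be the matrix units and put
\[
    z_{ij} = \frac{\overline{(A_l)_{ij}}}{\operatorname{tr}(A_l^*A_l)}\, z ,
    \qquad \text{so that} \qquad
    \sum_{i,j} (A_l)_{ij}\, z_{ij} = z .
\]

If $L = L^*$, then $\Theta = \Pi_r^{\oplus d}$ and $\Pi_r' = \Pi_r$, and the $(i,j)$ block of $\rho^*Y\rho$ is $e_{ij} \otimes Y$.
We take $Z = (z_{ij})_{i,j}$, which is self-adjoint because $A_l$ and $z$ are.

If $L \not\cong L^*$, then $L^*(X) = a^*$ gives $\Theta = \Pi_r^{\oplus d} \oplus (\Pi_r')^{\oplus d}$.
The block of $\rho^*Y\rho$ in the row of $w^i$ and the column of $v^j$ is $e_{ij} \otimes Y$.
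We let $Z$ have the block $z_{ij}$ in this position, the block $z_{ij}^*$ in the transposed position, and zeros elsewhere.

In both cases $\|Z\|$ and $\|Y\|$ are bounded by a constant times $\|z\|$.
By \eqref{eq:approx}, each $\Pi_r'(e_{ij} \otimes Y - z_{ij})\Pi_r$ is bounded by a constant times $r^2\|z\|$.
Multiplying by $(A_l)_{ij}$ and summing over $i$ and $j$ proves the lemma.
\end{proof}

The error in Lemma \ref{lem:simulate} is proportional to $\|z\|$.
We therefore need perturbations that open a gap comparable to their own size.
We use that stable rank one and real rank zero pass to matrix algebras, and that under real rank zero the self-adjoint elements with finite spectrum are dense in all self-adjoint elements \cite{rieffel, brownpedersen}.

\begin{lem}\label{lem:gap}
Let $\calA$ have stable rank one and real rank zero, and let $a \in M_d(\calA)$ and $\eta > 0$.
Then there is a $z \in M_d(\calA)$ with $\|z\| \leq 2\eta$ such that $a + z$ is invertible and $\|(a+z)^{-1}\| \leq 1/\eta$.
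If $a$ is self-adjoint, then $z$ can be chosen self-adjoint.
\end{lem}
\begin{proof}
Choose an invertible $b$ with $\|a - b\| \leq \eta$, write $b = u|b|$ with $u$ unitary, and let $a + z = u(|b| + \eta)$.
If $a$ is self-adjoint, choose $b$ self-adjoint with finite spectrum instead, and move each of its eigenvalues away from zero by $\eta$.
\end{proof}

\begin{thm}\label{thm:dense}
Let $\calA$ be a unital AH algebra with slow dimension growth, stable rank one and real rank zero.
For every irreducible pencil $L$, the set of $X \in \calA_\sa^g$ for which $L(X)$ is invertible is open and dense.
\end{thm}
\begin{proof}
Openness is clear, and a constant irreducible pencil is an invertible matrix.
By Lemma \ref{lem:adjoint}(2) we may thus assume that $L$ is as in Definition \ref{defn:test}.
By Lemmas \ref{lem:generalposition} and \ref{lem:test}, it suffices to approximate those $X$ for which $\widetilde L(X)$ is bounded below.

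Fix such an $X$, and let $a = L(X)$, $l$ and $c$ be as in Lemma \ref{lem:simulate}.
Choose $r > 0$ with $r^2 < 1/(4c)$, and let $0 < \eta < r/(32c^2)$ be arbitrary.
Take $z$ from Lemma \ref{lem:gap} and then $Y$ from Lemma \ref{lem:simulate}, and put $f = A_l \otimes Y$.
Both $z$ and $f$ have norm at most $2c\eta$, which is less than $r/2$.

Let $y$ be either $z$ or $f$.
Decompose the source of $a + y$ using $\Pi_r$ and its target using $\Pi_r'$:
\[
    a + y = \begin{pmatrix} a_0 + y_{00} & y_{01} \\ y_{10} & a_1 + y_{11} \end{pmatrix}.
\]
Here $\|a_1^{-1}\| \leq 1/r$, so $a_1 + y_{11}$ has an inverse of norm at most $2/r$.
Consequently $a + y$ is invertible if and only if the Schur complement
\[
    s(y) = a_0 + y_{00} - y_{01}(a_1 + y_{11})^{-1}y_{10}
\]
is invertible, and then $s(y)^{-1}$ is a corner of $(a+y)^{-1}$.
In particular, $s(z)$ is invertible with $\|s(z)^{-1}\| \leq 1/\eta$.

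The last term of $s(y)$ has norm at most $8c^2\eta^2/r$, and $\|f_{00} - z_{00}\| \leq 2cr^2\eta$ by Lemma \ref{lem:simulate}.
Therefore
\[
    \|s(f) - s(z)\| \leq 2cr^2\eta + \frac{16c^2\eta^2}{r} < \eta ,
\]
and so $s(f)$ is invertible.
Hence $a + f$ is invertible in $B(H^d)$, and thus in $M_d(\cal A)$.
Finally, $a + f = L(X')$, where $X'$ is obtained from $X$ by replacing $X_l$ with $X_l + Y$.
Since $\|Y\| \leq 2c\eta/\|A_l\|$ and $\eta$ can be arbitrarily small, this proves density.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (1).
The product $\calA_\sa^\N$ is completely metrisable.
There are countably many full matrices over $k\langle x \rangle$, and each involves finitely many variables.
By Lemma \ref{lem:linearise} and Theorem \ref{thm:dense}, each of them is invertible on a dense open set of sequences.
The sequences that meet a given non-empty open subset of $\calA_\sa$ also form a dense open set, and $\calA$ is separable.
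By Baire's theorem, a comeagre set of sequences $X$ therefore makes all full matrices invertible and has $\{X_l\}$ dense in $\calA_\sa$.
For such an $X$, Theorem \ref{thm:cohn} gives a $*$-homomorphism $\calF \to \calA$.
It is injective because $\calF$ is a skew field, and its image is dense because it contains all $X_l + iX_{l'}$.
This proves (3).

Clearly (3) implies (2).
Finally, let $D \subset \calA$ be as in (2).
By density the unit of $D$ is that of $\calA$, so the non-zero elements of $D$ are invertible in $\calA$.
They are dense in $\calA$, and those of the form $b + b^*$ with $b \in D$ are dense in $\calA_\sa$.
This is (1).
\end{proof}

\begin{rem}
Some condition on the size of the matrices is needed.
The algebra $M_N(\C)$ has stable rank one and real rank zero, but it satisfies a polynomial identity and so contains no free field.
We used slow dimension growth only through Lemma \ref{lem:generalposition}.
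We do not know whether it can be weakened to the absence of finite-dimensional representations.
\end{rem}

\section{Applications to regular rings and ortholattices}\label{sec:applications}

We now apply Theorem \ref{thm:main} to an algebra that has a Toeplitz extension with non-zero index.

\begin{ex}\label{ex:bd}
Let $U$ be the bilateral shift on $\ell^2(\Z)$.
Let $\calB_j$ be the norm closure of the band matrices that commute with $U^{2^j}$.
The Fourier transform identifies $\calB_j$ with $M_{2^j}(C(S^1))$.
The closure $\calA$ of $\bigcup_j \calB_j$ is the Bunce--Deddens algebra of type $2^\infty$.
It has slow dimension growth, and it has stable rank one and real rank zero \cite{blackadarkumjian, bdr}.

Split $\ell^2(\Z) = H_+ \oplus H_-$ into the two half-lines, with $H_+ = \ell^2(\N)$.
For $T \in \calA$, let $T_\pm$ be the compression of $T$ to $H_\pm$.
The difference $T - (T_+ \oplus T_-)$ has finite rank if $T$ is a band matrix, and so it is compact for all $T \in \calA$.
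In particular, $T \mapsto T_\pm$ is multiplicative modulo compact operators.
Note that $U_+ = W$.
\end{ex}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
Let $\calA$ be as in Example \ref{ex:bd}.
A comeagre subset of $\calA_\sa^\N$ is dense, so we can choose $X$ as in Theorem \ref{thm:main}(3) with $\|X_1 + iX_2 - U\| < \varepsilon$.
Write $X_\pm$ for the sequence of compressions.

If $M$ is full, then $M(X)$ is invertible, and so $M(X_\pm)$ is invertible modulo compact operators.
By Atkinson's theorem it is also invertible modulo the ideal $F(H_\pm)$ of finite rank operators.
Theorem \ref{thm:cohn} therefore gives injective $*$-homomorphisms
\[
    \psi_\pm \colon \calF \longrightarrow B(H_\pm)/F(H_\pm), \qquad x_l \longmapsto [(X_l)_\pm].
\]
Let $R \subset B(H_+)$ be the preimage of $\psi_+(\calF)$.
This is a unital subring that contains $k$ and $F(H_+)$ and is closed under adjoints.

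Let $T \in R$, with $[T] = \psi_+(\varphi)$.
If $\varphi = 0$, then $T$ has finite rank, and so does its Moore--Penrose inverse $T^\dagger$.
If $\varphi \neq 0$, then $T$ is Fredholm, and $T^\dagger$ is a bounded inverse of $T$ modulo finite rank operators, so that $[T^\dagger] = \psi_+(\varphi^{-1})$.
In both cases $T^\dagger \in R$ and $TT^\dagger T = T$.
Hence $R$ is $*$-regular.

The operator $S = (X_1 + iX_2)_+$ lies in $R$ and satisfies $\|S - W\| < \varepsilon < 1$.
So $W^*S$ is invertible in $B(H_+)$, which shows that $S$ is injective and Fredholm of index $-1$.
Therefore $S^\dagger S = 1$ and $SS^\dagger \neq 1$.
\end{proof}

\begin{rem}
There is no conflict with Theorem \ref{thm:aramenal}.
The operator $S$ identifies the ranges of the projections $1$ and $SS^\dagger$, but no isometry in $R$ does so.
In particular, the square root of $S^*S$ does not lie in $R$.
\end{rem}

Every countable subfield of $\C$ is contained in a field $k$ of the kind we have fixed, so Theorem \ref{thm:ring} holds over all of them.
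It does not hold over $\R$:

\begin{lem}\label{lem:real}
A $*$-regular ring of operators that contains the real scalars is directly finite.
\end{lem}
\begin{proof}
Let $h$ be a self-adjoint element of such a ring $R$.
For each $\lambda \in \R$ the operator $h - \lambda$ has closed range, so $\lambda$ is not an accumulation point of the spectrum of $h$.
Hence $h$ has finite spectrum.
If $ba = 1$ in $R$, then $(a^*a)^{-1/2}$ is therefore a real polynomial in $a^*a$, and $u = a(a^*a)^{-1/2}$ is an isometry in $R$.
By Theorem \ref{thm:aramenal} it is unitary.
So $a$ is invertible and $ab = 1$.
\end{proof}

Recall that a ring is \emph{unit-regular} if the element $b$ in $aba = a$ can always be chosen invertible, and \emph{stably finite} if all its matrix rings are directly finite.
Unit-regular rings are directly finite, and unit-regularity passes to quotients.
Using both half-lines separates the two halves of Handelman's question for rings of operators.

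\begin{cor}
There is a $*$-regular ring of operators that is stably finite but not unit-regular.
\end{cor}
\begin{proof}
Let $R'$ consist of the operators $T' \oplus T''$ on $H_+ \oplus H_-$ for which there is a $\varphi \in \calF$ with $[T'] = \psi_+(\varphi)$ and $[T''] = \psi_-(\varphi)$.
We call $\varphi$ the symbol of $T' \oplus T''$.
As in the proof of Theorem \ref{thm:ring}, $R'$ is closed under adjoints and Moore--Penrose inverses, so it is $*$-regular.
It surjects onto $R$, and hence it is not unit-regular.

An element of $R'$ with symbol $\varphi$ differs from $\varphi(X) \in \calA$ by a compact operator.
Indeed, the two resulting homomorphisms from $\calF$ to the Calkin algebra of $\ell^2(\Z)$ agree on $k\langle x \rangle$, so they agree by Theorem \ref{thm:cohn}.
Now let $T \in M_n(R')$ be left invertible.
Its symbol is a left invertible square matrix over a skew field, and so it is invertible.
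Thus $T$ is an injective compact perturbation of an invertible operator.
It is therefore invertible, and its left inverse is a two-sided inverse.
\end{proof}

Two elements of a bounded lattice are \emph{perspective} if they have a common complement.
In a complete modular ortholattice this relation is transitive, because such a lattice is a continuous geometry \cite{kaplansky}.
Without completeness this fails even inside the lattice of a Hilbert space.

\begin{cor}
The lattice of closed subspaces of a separable Hilbert space contains a modular sub-ortholattice in which perspectivity is not transitive.
\end{cor}
\begin{proof}
Write $H = H_+$.
The ring $M_2(R)$ is regular, so the ranges of its elements form a set $\mathcal L$ of closed subspaces of $H \oplus H$.
In a regular ring the sum of two principal right ideals is principal, so $\mathcal L$ is closed under algebraic sums.
It is closed under orthogonal complements, because $T^*T'T^* = T^*$ implies $(\ran T)^\perp = \ran(1 - T'T^*)$.
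Hence $\mathcal L$ is a sub-ortholattice in which joins are algebraic sums, and so it is modular.

The subspaces $H \oplus 0$ and $0 \oplus H$ have the diagonal as a common complement.
The subspaces $0 \oplus H$ and $SH \oplus 0$ have the common complement
\[
    \ran \begin{pmatrix} S & 1 - SS^\dagger \\ 1 & 0 \end{pmatrix}
    = \{(S\xi + \zeta, \xi) : \xi \in H,\ \zeta \perp SH\}.
\]
However, $SH \oplus 0$ is properly contained in $H \oplus 0$, so these two have no common complement in $\mathcal L$.
\end{proof}

\begin{rem}
Our construction rests on Baire's theorem and does not produce an explicit operator $S$.
The ring $R$ is also not simple, since the finite rank operators form an ideal.
We leave open whether a simple $*$-regular ring of bounded operators must be directly finite.
\end{rem}

\end{document}
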